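# Free transport for arbitrary convex potentials: C\*-isomorphisms and strong convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded free Gibbs law with a convex potential generates a free group factor. The potential need not be strictly convex, differentiable or finite, and a small amount of negative curvature is allowed. For potentials with Lipschitz gradient we also obtain an isomorphism with the semicircular C\*-algebra. In particular, every matrix model with a convex, confining polynomial potential converges strongly to generators of that C\*-algebra.

## 1. Introduction

### Previous results

Let $X$ be an $n$-tuple with the free Gibbs law of a potential $V$, and let $S$ be a standard free semicircular $n$-tuple.

- **Von Neumann algebras.** Dabrowski, Guionnet and Shlyakhtenko [DGS, Theorem 1] proved $W^*(X)\cong W^*(S)$ for uniformly "h-convex" $C^6$ potentials. They assume that suitably bounded Gibbs laws exist along a path to the quadratic potential. Jekel [J] proved the isomorphism, in triangular form, when $0<c\le \operatorname{Hess}V\le C$. Diez [Di] obtained an embedding into $L(\mathbb F_2)$ under an intrinsic condition of strictly positive curvature.
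- **C\*-algebras.** The isomorphism $C^*(X)\cong C^*(S)$ is known for potentials close to quadratic, by Guionnet–Shlyakhtenko [GS2] and Jekel–Li–Shlyakhtenko [JLS].
- **Strong convergence** of the matrix models is known under the operator convexity condition of [GS1], which $x^4$ fails. Jekel, Nikitopoulos and Parraud [JNP] proved it under bounds on the second derivative of the non-quadratic part of $V$.

To my knowledge these are the best previous results. We remove uniform convexity and smoothness from the von Neumann algebra isomorphism. We prove the other two conclusions under ordinary convexity.

### Definitions

All tracial von Neumann algebras $(M,\tau)$ are assumed Connes embeddable, as in the scalar case of [DGS]. Tuples are self-adjoint, with $\|x\|=\max_i\|x_i\|$, $\|x\|_2^2=\sum_i\tau(x_i^2)$ and mean $\tau(x)\in\mathbb R^n$. Let $\Sigma_R$ be the compact space of laws of $n$-tuples with $\|x\|\le R$.

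A *continuous convex potential* is a continuous $V:\Sigma_R\to\mathbb R$ such that $x\mapsto V(x)$ is convex in every $M$ and
$$V(E_Ax)\le V(x)\quad\text{for all von Neumann subalgebras }A\subset M.\tag{1}$$
This is the E-convexity of [GJNS]. Condition (1) follows from convexity whenever $V$ has a gradient $\nabla V(x)\in W^*(x)^n$, because then $\nabla V(E_Ax)\perp x-E_Ax$.

A *convex potential* is an increasing limit $V:\Sigma_R\to(-\infty,\infty]$ of a sequence of continuous ones. Examples are:

- $\tau(P(x))$, for a self-adjoint polynomial $P$ whose trace is convex on matrices of norm at most $R$;
- $(\operatorname{tr}\otimes\tau)\,\phi(A_0\otimes1+\sum A_i\otimes x_i)$, for Hermitian matrices $A_i$ and lower semicontinuous convex $\phi:\mathbb R\to(-\infty,\infty]$;
- sums and maxima of these.

So $\tau|x_1+x_2|$, logarithmic barriers and hard constraints such as $\sum x_i^2\le1$ are all allowed.

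Call $V$ *regular* if it is continuous and has a gradient that is $\|\cdot\|$-bounded and $\|\cdot\|_2$-Lipschitz on $\{\|x\|\le R\}$, uniformly in $M$. Call $V$ *smooth* if it is a uniform limit of traces of polynomials $P_k$ whose cyclic gradients $\mathcal DP_k$ converge in operator norm, together with three Fréchet derivatives, uniformly on these balls.

Fix a free ultrafilter $\omega$. On spaces of Hermitian $N\times N$ tuples, use the Lebesgue measure of the Euclidean norm $N\|\cdot\|_2$. The microstates free entropy of $\lambda\in\Sigma_R$ is
$$\chi(\lambda)=\inf_{\mathcal O\ni\lambda}\lim_{N\to\omega}N^{-2}\log\operatorname{vol}\{x:\|x\|\le R,\ \operatorname{law}(x)\in\mathcal O\},$$
where $\mathcal O$ ranges over open sets. It is upper semicontinuous. We call $\lambda$ a *Gibbs law* for $V$ if $\chi(\lambda)-V(\lambda)$ is finite and maximal among laws with the same mean. This includes all global maximizers, which exist unless $\chi-V\equiv-\infty$.

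A *Lipschitz function* $f$ is a family of maps $L^2(M)_{sa}^d\to L^2(M)_{sa}^{d'}$ that commute with trace-preserving embeddings and are $\|\cdot\|_2$-Lipschitz uniformly in $M$. In particular $f(x)$ has entries in $L^2(W^*(x))$.

### New results

**Theorem A.** Put $\kappa=10^{-5}(nR)^{-2}$. Suppose $V+\frac\kappa2\|\cdot\|_2^2$ is a convex potential on $\Sigma_R$, and let $X$ have a Gibbs law for $V$.

1. There is a standard semicircular $n$-tuple $S$ with $W^*(X)=W^*(S)\cong L(\mathbb F_n)$. Moreover $X=F(S)$ for a Lipschitz function with $\operatorname{Lip}F\le600nR$, and $C^*(X)\subset C^*(S)$. There is no other Gibbs law with the same mean.
2. If $V$ is regular and $\|X\|<R$, then also $S=g(X)$ for a Lipschitz function $g$, and $C^*(X)=C^*(S)$.

If $V$ is smooth and convex, both conclusions hold for every $X$ with $\|X\|<R$ that solves the Schwinger–Dyson equation
$$\tau(\mathcal D_iV(X)\,q(X))=(\tau\otimes\tau)(\partial_iq(X))\quad\text{for all }i\text{ and all polynomials }q.\tag{SD}$$

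The potentials of [DGS, Theorem 1] are convex, as noted in that paper. They are smooth because its cyclic Haagerup norms dominate the Fréchet derivatives of $\mathcal DV$. So Theorem A upgrades that theorem to C\*-isomorphisms and global bi-Lipschitz transport, with no hypothesis along a path.

The C\*-statement comes from a general fact.

**Theorem B.** Let $S$ be a finite standard semicircular family, let $F,g$ be Lipschitz functions, and put $X=F(S)$. Then $X$ has entries in $C^*(S)$, and $g(X)$ has entries in $C^*(X)$.

For polynomials, no hypothesis is needed beyond convexity and existence of the model.

**Theorem C.** Let $P=P^*$ be a polynomial such that $\operatorname{tr}P$ is convex on Hermitian tuples of every size and $\int_{\mathbb R^n}e^{-P}<\infty$. Then (SD) has a unique bounded embeddable solution $X$ in law, and there is a trace-preserving isomorphism $C^*(X)\cong C^*(S_1,\dots,S_n)$. If $X^N$ has density proportional to $e^{-N^2\operatorname{tr}P}$, then for every polynomial $p$,
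$$\operatorname{tr}p(X^N)\to\tau(p(X))\quad\text{and}\quad\|p(X^N)\|\to\|p(X)\|\quad\text{in probability.}$$

Some bound on negative curvature is necessary in Theorem A: a deep double well produces nontrivial projections in $C^*(X)$, and $C^*(S)$ has none. The Lipschitz inverse needs $\|X\|<R$, as the arcsine law ($n=1$, $V=0$) shows. We do not decide whether $C^*(X)=C^*(S)$ always holds in part 1. We also do not treat the operator-valued extension in [DGS].

We use heat-flow transport, following [OV, KM] and, in the free setting, [J]. Two further ingredients replace the usual Hessian bounds. At a large time, unitary invariance itself creates uniform convexity. Near time zero, finite entropy is enough to invert the flow. For the standard inequalities for log-concave measures, see [BGL].

## 2. Proof of Theorem B

Let $M=W^*(S_1,\dots,S_d)$ and let $S'$ be a free copy of $S$. Let $\alpha_\theta$ be the rotation automorphisms of $W^*(S,S')$, with $\alpha_\theta S=S\cos\theta+S'\sin\theta$. Let $\delta$ be their generator on $L^2$. It is a derivation on the bounded elements of its domain. We use two standard facts.

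**(F1)** [Bo] The space $L^2(M)$ is the orthogonal sum of finite-dimensional spaces $\mathcal H_k$ of polynomials. On $\mathcal H_k$ we have $E_M\alpha_\theta=\cos^k\theta$ and $\|a\|\le(k+1)\|a\|_2$. For $a=\sum a_k$ it follows that $\|\delta a\|_2^2=\sum k\|a_k\|_2^2$.

**(F2)** [Sh] The rule $(b\otimes c)\#S_j'=bS'_jc$ identifies $L^2(M\bar\otimes M^{op})^d$ with the closed span of $MS'M$. The self-adjoint elements $\zeta=\sum\Theta_j\#S_j'$ with bounded $\Theta_j$ form an $M$-valued semicircular system, and
$$\|\zeta\|\le2\|E_M\zeta^2\|^{1/2},\qquad E_M\zeta^2=(\mathrm{id}\otimes\tau)\Big(\sum_j\Theta_j\Theta_j^*\Big).$$

**Lemma 1.** If $a\in L^2(M)\cap\operatorname{dom}\delta$ and $\delta a$ is bounded, then $a\in C^*(S)$ and
$$\|a\|\le\theta\|\delta a\|+2(\sin\theta)^{-3}\|a\|_2\qquad(0<\theta<\pi/2).$$
Hence an $L^2$-convergent sequence with $\sup_k\|\delta a_k\|<\infty$ converges in norm.

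*Proof.* We have $\|a-E_M\alpha_\theta a\|\le\theta\|\delta a\|$. By (F1) and Cauchy–Schwarz, the series $E_M\alpha_\theta a=\sum\cos^k\theta\,a_k$ converges in norm. Its norm is at most $(\sum(k+1)^2\cos^{2k}\theta)^{1/2}\|a\|_2$. ∎

A similar regularization appears in [JL].

**Lemma 2.** If $a=f(S)$ is a component of an $L$-Lipschitz function, then $\delta a=\sum\Theta_j\#S_j'$ with $\|\Theta_j\|\le L$. In particular $\|\delta a\|\le2\sqrt dL$.

*Proof.* Since $\alpha_\theta a=f(\alpha_\theta S)$, we have $\|\alpha_\theta a-a\|_2=O(\theta)$, so $a\in\operatorname{dom}\delta$. By (F1), $\delta a=\sum\Theta_j\#S_j'$ with $\Theta_j\in L^2$.

Since $\delta a$ is self-adjoint, $\Theta_j$ is fixed by the conjugate-linear $*$-automorphism $b\otimes c\mapsto c^*\otimes b^*$. So is the projection $e=1_{(L,\infty)}(|\Theta_j|)$. Let $S''$ be $S'$ with its $j$th entry replaced by $(1-2e)\#S_j'$. As $1-2e$ is unitary, $S''$ has the same $M$-valued covariance as $S'$. So there is a trace-preserving embedding $\beta$ that fixes $M$ and sends $S'$ to $S''$. Then
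$$\|\beta\alpha_\theta a-\alpha_\theta a\|_2\le L|\sin\theta|\,\|S''-S'\|_2.$$
Dividing by $\theta$ and letting $\theta\to0$ gives $\|\Theta_je\|_2\le L\|e\|_2$. Hence $e=0$. ∎

*Proof of Theorem B.* The lemmas give $X_i\in C^*(S)$ and $\delta X_i=\sum_j\Theta_{ij}\#S_j'$ for a bounded matrix $\Theta$. Let $Z$ be a standard semicircular tuple free from $M$, and let $\varepsilon>0$. We claim that
$$E_M\big(W^*(X+\varepsilon Z)\big)\subset C^*(X).\tag{2}$$

Let $b$ be a self-adjoint polynomial in $X+\varepsilon Z$. By Wick's formula, $E_Mb=q(X)$, where the polynomial $q$ is obtained by pairing the $Z$'s without crossings. The projection $b_1$ of $b$ onto the closed span of $MZM$ is obtained by leaving one $Z$ unpaired and outside all pairs. Therefore
$$b_1=\varepsilon\sum_iQ_i\#Z_i,\qquad Q_i=\partial_iq(X).$$
This projection is $M$-bimodular, so $E_Mb_1^2\le E_Mb^2$. Writing $Q$ for the row $(Q_i)$, we get $\varepsilon^2(\mathrm{id}\otimes\tau)(QQ^*)\le\|b\|^2$. The Leibniz rule gives $\delta(q(X))=\sum_j(Q\Theta)_j\#S_j'$. By (F2),
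$$\|\delta(E_Mb)\|\le2\varepsilon^{-1}\|\Theta\|\,\|b\|.$$

By Kaplansky's theorem, any self-adjoint $b\in W^*(X+\varepsilon Z)$ is an $L^2$-limit of a bounded sequence of such polynomials. Their expectations lie in $C^*(X)$ and converge in norm by Lemma 1. This proves (2).

The tuple $g(X+\varepsilon Z)$ is bounded, because it is a Lipschitz function of $(S,Z)$. So $E_Mg(X+\varepsilon Z)$ has entries in $C^*(X)$. These tuples are Lipschitz functions of $S$ with constant at most $\operatorname{Lip}g\operatorname{Lip}F$. They tend to $g(X)$ in $L^2$ as $\varepsilon\to0$. By Lemmas 1 and 2 they converge in norm. ∎

## 3. Matrix models and their heat flow

Limits in $N$ are along $\omega$, and $\mathcal M=\prod_\omega M_N(\mathbb C)$ is the tracial ultraproduct. Let $\mathbb H_N$ be the space of *traceless* Hermitian $n$-tuples. Let $G\in\mathbb H_N$ have density proportional to $e^{-N^2\|x\|_2^2/2}$. Recall that $\mathbb P(\|G\|\le3)\to1$. Gradients and Hessians refer to $\|\cdot\|_2$. Maps defined on centered tuples are extended by first subtracting the mean.

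View $L^2(\mathcal M)$ inside the Hilbert space ultraproduct. For uniformly Lipschitz matrix maps $f_N$ and a Lipschitz function $f$, write $f_N\to f$ if $(f_N(x_N))$ represents $f(x)$ whenever $(x_N)$ represents a tuple $x$ in $L^2(\mathcal M)$. This relation is preserved by sums and compositions. It is also preserved by limits that are uniform in $N$ on $\|\cdot\|_2$-bounded sets.

**Lemma 3.** Let $f_N\to f$ and let $y=[y_N]$ be a tuple in $\mathcal M$. There are events of probability tending to $1$ such that, for any choice of outcomes in them, $f_N(y_N,G)$ represents $f(y,S)$, with $S$ standard semicircular and free from $y$. Moreover,
$$\mathbb E\|f_N(y_N,G)\|_2^2\to\|f(y,S)\|_2^2,\qquad \mathbb Ef_N(\cdot,G)\to E_Mf(\cdot,S).$$
In the last expression $S$ is free from $M$. The same holds for several independent copies of $G$.

*Proof.* The first statement is Voiculescu's asymptotic freeness theorem. Fourth moments are bounded, so it gives $\mathbb E\|(f_N-p)(y_N,G)\|_2^2\to\|(f-p)(y,S)\|_2^2$ for every polynomial $p$. The last statement holds for polynomials by Wick's formula, and follows for $f$ by approximation. ∎

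### Models

Fix $a\in\mathbb R^n$ with $r:=R-\max|a_i|>0$. Put
$$K=K_R=\{x:\tau(x)=0,\ \|x+a\|\le R\},$$
and let $K^N=K\cap\mathbb H_N$. This set lies between the centered balls of radii $r$ and $2R$. Every element of $K$ in $\mathcal M^n$ lifts to elements of $K^N$: lift it, subtract the mean, and multiply by $1-o(1)$.

A *convex model* is a sequence of unitarily invariant convex functions $V_N:K^N\to\mathbb R$ with the following properties.

- The $V_N$ are uniformly bounded and have a common $\|\cdot\|_2$-modulus of continuity.
- The limit $V([x_N])=\lim V_N(x_N)$ depends only on the law and satisfies (1).

For $\kappa\ge0$, a *$\kappa$-model* is a sequence $V_N$ such that $V_N+\frac\kappa2\|\cdot\|_2^2$ is a convex model. It is *$\Lambda$-regular* if $V$ has a centered gradient on $K$ that is $\Lambda$-Lipschitz and satisfies $\|\nabla V\|\le\Lambda$. Write
$$d\mu^N=\mathcal Z_N^{-1}1_{K^N}e^{-N^2V_N}dx,\qquad\mathcal P=\lim N^{-2}\log\mathcal Z_N.$$

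For a convex model, define the Moreau envelope
$$V_{N,\varepsilon}(x)=\min_{z\in K^N}\Big[V_N(z)+\frac{\|z-x\|_2^2}{2\varepsilon}\Big],$$
and let $J^N_\varepsilon x$ be the minimizer. The map $J_\varepsilon^N$ is $1$-Lipschitz. The envelope is convex and is at most $V_N$ on $K^N$. Its gradient $(x-J^N_\varepsilon x)/\varepsilon$ is $\varepsilon^{-1}$-Lipschitz.

**Lemma 4.** For a convex model:

(a) $J^N_\varepsilon\to J_\varepsilon$, where $J_\varepsilon$ is the corresponding minimizer for $V$.

(b) For each $L$ there is $\eta(\varepsilon)$, tending to $0$ as $\varepsilon\to0$, with the following property. If $f(z)\le f(x)+L\|z-x\|_2$ for all $z\in K^N$ and $x\in\mathbb H_N$, then for large $N$
$$\int_{\mathbb H_N}e^{-N^2(V_{N,\varepsilon}+f)}\le2e^{\eta(\varepsilon)N^2}\int_{K^N}e^{-N^2(V_N+f)}.$$

*Proof.* (a) By the lifting property, $[J^N_\varepsilon x_N]$ is the minimizer in $\mathcal M$. It is unique by strict convexity. By (1) it lies in $W^*(x)^n$ and can be computed there. So it defines a Lipschitz function.

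(b) Fix a small $\theta>0$. Put $\sigma=\theta r/3$, $J=J_\varepsilon^Nx$, $\rho=\|x-J\|_2$ and $z=(1-\theta)x+\sigma G$. By the Cameron–Martin formula and symmetry,
$$\mathbb P\big(\|z-(1-\theta)J\|\le\theta r\big)\ge\tfrac12e^{-N^2\rho^2/2\sigma^2}.$$
On this event $z\in K^N$ and $\|z-J\|_2=O(\theta)$. Hence
$$V_N(z)+f(z)\le V_N(J)+f(x)+L^2\rho^2/\theta+o_\theta(1).$$
If $1/(2\varepsilon)\ge1/(2\sigma^2)+L^2/\theta$, it follows that
$$\mathbb E\big[(1_{K^N}e^{-N^2(V_N+f)})(z)\big]\ge\tfrac12e^{-N^2(V_{N,\varepsilon}(x)+f(x)+o_\theta(1))}.$$
Integrate over $x$. The left side becomes $(1-\theta)^{-\dim\mathbb H_N}\int_{K^N}e^{-N^2(V_N+f)}$. ∎

### The score

Take a $\kappa$-model and $t>0$ with $\kappa t\le1/2$. Let $\mu^N_t$ be the law of $x+\sqrt tG$, where $x\sim\mu^N$ is independent of $G$. Its density is $\mathcal Z_N^{-1}e^{-N^2U^N_t}$, where
$$U^N_t(y)=-N^{-2}\log\mathbb E\big[(1_{K^N}e^{-N^2V_N})(y+\sqrt tG)\big]\ge\inf V_N.$$
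Since $\operatorname{vol}K^N\ge e^{-CN^2}$, the function $U^N_t$ is bounded on $\|\cdot\|_2$-bounded sets, uniformly in $N$.

Let $\nu_{t,y}$ be the probability measure proportional to $e^{-N^2\|x-y\|_2^2/2t}d\mu^N(x)$, and let $m^N_t(y)$ be its mean. The score is
$$\xi^N_t(y):=\nabla U^N_t(y)=\frac{y-m^N_t(y)}t,\qquad\text{and}\qquad Dm^N_t(y)=\frac{N^2}t\operatorname{Cov}(\nu_{t,y}).$$
By the Brascamp–Lieb inequality, $\nu_{t,y}$ has Poincaré constant at most $N^{-2}t/(1-\kappa t)$. Therefore
$$-\frac\kappa{1-\kappa t}\le D\xi^N_t\le\frac1t.\tag{3}$$
This argument also applies with negative $\kappa$ when $V_N$ is uniformly convex.

The derivatives of $\int\psi\,d\nu_{t,y}$ are covariances. So the same Poincaré inequality gives, for Hilbert space valued $\psi$ on $K^N$,
$$\operatorname{Lip}\Big(y\mapsto\int\psi\,d\nu_{t,y}\Big)\le2\operatorname{Lip}\psi.\tag{4}$$
It also shows that $\xi_t^N(y)$ is locally Lipschitz in $t>0$, uniformly in $N$ and in bounded $y$.

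**Lemma 5.** We have $\xi^N_t\to\xi_t$ for a Lipschitz function $\xi_t$. If the model is $\Lambda$-regular and $R'<R$, then $\xi_t$ is bounded by $C$ and $C$-Lipschitz on $K_{R'}$ for $0<t\le t_0$. Here $C$ and $t_0>0$ depend only on $n,R,R',\Lambda,\kappa$.

*Proof.* Let $\tilde\xi$ be the score of $V_N+\frac\kappa2\|\cdot\|_2^2$, and put $s=t/(1-\kappa t)$. Completing the square gives $\xi_t^N(y)=\frac st\big(\tilde\xi_s(\frac sty)-\kappa y\big)$. So we may assume $\kappa=0$.

Let $y$ range over a $\|\cdot\|_2$-bounded set. Define $\nu^\varepsilon$ on $\mathbb H_N$ like $\nu_{t,y}$, with $V_{N,\varepsilon}$ in place of $V_N$. Lemma 4(b) gives $d\nu_{t,y}/d\nu^\varepsilon\le2e^{\eta(\varepsilon)N^2}$. By Talagrand's inequality,
$$W_2(\nu_{t,y},\nu^\varepsilon)^2\le2t\eta(\varepsilon)+o(1).$$

For $h\le(1/\varepsilon+1/t)^{-1}$, run the Langevin algorithm
$$x_0=y,\qquad x_{j+1}=x_j-h\nabla V_{N,\varepsilon}(x_j)-\frac ht(x_j-y)+\sqrt{2h}\,G_{j+1}.$$
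With $\gamma=1-h/t$, the bound of [Da, Theorem 1] reads, in our normalization,
$$W_2(\operatorname{law}x_j,\nu^\varepsilon)\le\gamma^jW_2(\delta_y,\nu^\varepsilon)+2(1+t/\varepsilon)\sqrt{nh}.$$
Choose $\varepsilon$ small, then $h$ small, then $j$ large. Then $\mathbb Ex_j$ approximates $m_t^N(y)$, uniformly for large $N$. By Lemmas 3 and 4(a), the maps $y\mapsto\mathbb Ex_j$ converge to $y\mapsto E_Mx_j$, where the chain is now driven by free semicircular tuples $S^{(j)}$. This proves the first claim.

Now suppose the model is $\Lambda$-regular. Let $\varepsilon\Lambda<1$ and $x\in K_{R-\varepsilon\Lambda}$. The map $z\mapsto x-\varepsilon\nabla V(z)$ is a contraction of $K$, and its fixed point is $J_\varepsilon x$. Thus
$$\nabla V_\varepsilon(x):=(x-J_\varepsilon x)/\varepsilon=\nabla V(J_\varepsilon x).\tag{5}$$
The free chain satisfies
$$x_j-y=\sum_{i<j}\gamma^{j-1-i}\big(-h\nabla V_\varepsilon(x_i)+\sqrt{2h}\,S^{(i+1)}\big).$$
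The total noise is semicircular with variance at most $2t$. For $y\in K_{R'}$ and small $t,\varepsilon$, induction shows that $\|x_j-y\|\le t\Lambda+2\sqrt{2t}$ and that (5) applies at every step.

Each $x_j$ is $1$-Lipschitz in $y$, since the update is $\gamma$-Lipschitz in $x_j$ and $(1-\gamma)$-Lipschitz in $y$. Hence
$$\frac{y-E_Mx_j}t=(1-\gamma)\sum_{i<j}\gamma^{j-1-i}E_M\nabla V(J_\varepsilon x_i)$$
is bounded by $\Lambda$ and $\Lambda$-Lipschitz on $K_{R'}$. So is its limit $\xi_t$. ∎

### The flow

Let $\Phi^N_{s,t}$ be the flow of $\dot y_u=\frac12\xi^N_u(y_u)$ from time $t$ to time $s$. It is unitarily equivariant. The heat equation is the continuity equation of this vector field, so $\Phi_{s,t}^N$ pushes $\mu^N_t$ to $\mu^N_s$.

**Lemma 6.** Fix $t>0$ with $\kappa t\le1/2$.

(a) For $0<s\le t$, the maps $\Phi^N_{s,t}$ and $\Phi^N_{t,s}$ converge to the mutually inverse flows of $\frac12\xi_u$. Their Lipschitz constants are at most $2$ and $\sqrt{t/s}$ respectively. The backward maps extend continuously to $s=0$. We have $\Phi_{0,t}^N\to\Phi_{0,t}$, and $\Phi_{0,t}^N$ pushes $\mu_t^N$ to $\mu^N$.

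(b) We have
$$\int_0^t\!\!\int\|\xi^N_s\|_2^2\,d\mu_s^N\,ds\le C(n,R,t)-2\big(N^{-2}\log\mathcal Z_N+\inf V_N\big).$$

(c) Let the model be $\Lambda$-regular. Suppose $f_N\to f$, and the law of $f_N(G)$ differs from $\mu_t^N$ by $o(1)$ in total variation. Put $Y_s=\Phi_{s,t}(f(S))$. If $Y_0\in K_{R'}$ with $R'<R$, then $Y_t=g(Y_0)$ for a Lipschitz function $g$. Its Lipschitz constant is bounded in terms of $n,R,R',\Lambda,\kappa,t$.

*Proof.* The Lipschitz bounds follow from (3). For $s>0$, convergence follows from Lemma 5 and Euler approximation.

The function $U_s=U_s^N$ satisfies $\partial_sU_s=\frac1{2N^2}\Delta U_s-\frac12\|\nabla U_s\|_2^2$. So along a trajectory,
$$\frac d{ds}U_s(y_s)=\frac1{2N^2}\Delta U_s(y_s)\ge-\kappa n.\tag{6}$$
The upper bound in (3) then gives
$$\|\xi_s^N(y_s)\|_2^2\le\frac2s\big(U_s(y_s)-\inf U_s\big)\le\frac2s\big(U_t(y_t)+n-\inf V_N\big).$$
Thus trajectories converge as $s\to0$, uniformly in $N$ and in bounded $y_t$. This proves (a).

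For (b), integrate (6) in $s$ with $y_t\sim\mu^N_t$. Integration by parts gives $\int\Delta U_s\,d\mu^N_s=N^2\int\|\xi^N_s\|_2^2\,d\mu^N_s$. Also, $N^2\int U_t\,d\mu^N_t+\log\mathcal Z_N$ is the entropy of $\mu_t^N$. By the second moment bound, this entropy is at most $C(n,R,t)N^2$.

For (c), Lemma 3 shows that $\mu^N$ concentrates within $\|\cdot\|_2$-distance $o(1)$ of $\{\|x+a\|\le R'\}$. Adding $\sqrt sG$ and applying Lemma 3 again gives $\|Y_s+a\|\le R'+3\sqrt s$.

Let $\pi$ be the nearest-point projection onto $K_{(R+R')/2}$. It is a Lipschitz function by Lemma 4(a) with $V=0$. On a short interval $[0,t_0]$, the path $Y_s$ solves $\dot y=\frac12\xi_s(\pi y)$. By Lemma 5 this vector field is bounded and uniformly Lipschitz. Let $g$ be its flow from $0$ to $t_0$, followed by $\Phi_{t,t_0}$. ∎

## 4. Construction of the transport

From now on $\kappa=10^{-5}(nR)^{-2}$ and $T=(200nR)^2$, so $\kappa T<1/2$. For a $\kappa$-model put
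$$\mathcal E=1+\max\big(0,-\mathcal P-\inf_N\inf V_N\big),\qquad I(\lambda)=-\inf_{\mathcal O\ni\lambda}\lim N^{-2}\log\mu^N(\operatorname{law}(x)\in\mathcal O).$$

**Proposition 7.** There are equivariant maps $F_N:\mathbb H_N\to K^N$ with $F_N\to F$ and $\operatorname{Lip}F_N\le600nR$, such that the law of $F_N(G)$ differs from $\mu^N$ by $o(1)$ in total variation. The tuple $X=F(S)$ has the following properties, with $C=C(n,R)$.

(a) For every $\ell>0$ there is a Lipschitz function $g$ with $\operatorname{Lip}g\le Ce^{\ell/2}$ and $\|g(X)-S\|_2\le C\sqrt{\mathcal E/\ell}$.

(b) If the model is regular and $\|X+a\|<R$, then $S=g(X)$ for a Lipschitz function $g$.

(c) Let $X'\in K$ have law $\lambda$, and let $S'$ be standard semicircular and free from $X$ and $X'$. For every polynomial $p$,
$$|\tau p(X'+\sqrt TS')-\tau p(X+\sqrt TS')|\le C(p,n,R)\sqrt{I(\lambda)}.$$

*Proof.* **Step 1: unitary invariance gives uniform convexity.** We use a unitary Schwinger–Dyson identity, of the kind used in [CGM].

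The measure $\nu_{t,y}$ is $e^{N^2\langle x,y\rangle/t}$ times a unitarily invariant measure. Differentiating under conjugation gives
$$\int\Big([A,x_k]+\frac{N^2}t\operatorname{tr}\Big(A\sum_i[x_i,y_i]\Big)x_k\Big)d\nu_{t,y}=0$$
for skew-Hermitian $A$, and hence for all $A$. Take $A$ to be the matrix unit $e_{pq}$, multiply on the left by $e_{qp}$, and sum over $p,q$. Since $\operatorname{tr}x_k=0$, we obtain
$$m^N_t(y)=\frac1t\int\psi(y,x)\,d\nu_{t,y}(x),\qquad\psi_k(y,x)=\sum_i[y_i,x_i]x_k.$$
For $\|x\|\le2R$, the map $\psi$ is $8nR^2$-Lipschitz in $y$ and $8nR\|y\|$-Lipschitz in $x$. By (4),
$$\|Dm^N_T(y)\|\le\frac{8nR^2+16nR\|y\|}T\le\frac12\qquad\text{if }\|y\|\le4\sqrt T.$$
Thus $\operatorname{Hess}U^N_T\ge1/(2T)$ on the centered ball $K^*$ of radius $4\sqrt T$.

The restrictions of $U_T^N$ to $K^*$ form a convex model. Indeed, their limit has gradient $\xi_T(y)\in W^*(y)^n$, so it depends only on the law and satisfies (1). Since $\|m_T^N\|\le2R$, this model is $\Lambda$-regular with $\Lambda=\Lambda(n,R)$. Its measure $\mu^{*N}$ is $\mu_T^N$ conditioned on $K^*$. Moreover $\mu^N_T(K^*)\to1$, because $2R+3\sqrt T<4\sqrt T$.

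**Step 2: transport for the new model.** Let $\Psi^N_{s,t}$ be its flow. By (3) with $\kappa$ replaced by $-1/(2T)$,
$$\operatorname{Lip}\Psi^N_{s,t}\le\sqrt{\frac{s+2T}{t+2T}}\qquad(0\le s\le t).\tag{7}$$
Along a trajectory we have $\frac d{dt}(y_t/\sqrt t)=-\frac12t^{-3/2}m^{*N}_t(y_t)$, and $m_t^{*N}$ takes values in $K^*$. Hence
$$\|y_u/\sqrt u-y_t/\sqrt t\|_2\le C/\sqrt t\qquad(t\le u).\tag{8}$$
By (7) and (8), the limits
$$A^N_s(z)=\lim_{t\to\infty}\Psi^N_{s,t}(\sqrt tz),\qquad B^N(y)=\lim_{t\to\infty}t^{-1/2}\Psi^N_{t,1}(y)$$
exist uniformly in $N$ and in the argument, and $B^N\circ A^N_1=\mathrm{id}$. So $A^N_s\to A_s$ and $B^N\to B$, with $\operatorname{Lip}A_s^N\le\sqrt{s+2T}$ and $\operatorname{Lip}B^N\le1$.

The $W_2$-distance from $\mu_t^{*N}$ to the law of $\sqrt tG$ is at most $C$. By (7), $A^N_s(G)$ therefore has law $\mu_s^{*N}$.

Put $Y=A_0(S)=\Psi_{0,1}(A_1(S))$. By Lemma 3, $\|Y\|\le2R+3\sqrt T$. Lemma 6(c) expresses $A_1(S)$ as a Lipschitz function of $Y$. Composing with $B$ gives
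$$S=g_*(Y),\qquad\operatorname{Lip}g_*\le C(n,R).$$

Set $F_N=\Phi^N_{0,T}\circ A_0^N$. Its Lipschitz constant is at most $2\sqrt{2T}<600nR$. The law of $F_N(G)$ is at most $(1+o(1))\mu^N$, so by continuity $F_N$ takes values in $K^N$. Part (b) follows from Lemma 6(c) applied to the original model.

**Step 3: inversion at time zero.** The argument is modelled on Nagumo's uniqueness criterion. Put $Y_t=\Phi_{t,T}(Y)$, so that $Y_0=X$. By Lemmas 6(b) and 3,
$$\sum_i\frac{\|Y_{t_{i+1}}-Y_{t_i}\|_2^2}{t_{i+1}-t_i}\le C\mathcal E$$
for every partition of $[0,T]$. Thus $\int_0^T\|\dot Y_t\|_2^2\,dt\le C\mathcal E$. Hardy's inequality gives
$$\int_0^T\frac{\|Y_t-X\|_2^2}t\,\frac{dt}t\le4C\mathcal E.$$
So some $t\in[Te^{-\ell},T]$ satisfies $\|Y_t-X\|_2^2\le4C\mathcal Et/\ell$. Since $\operatorname{Lip}\Phi_{T,t}\le\sqrt{T/t}\le e^{\ell/2}$,
$$\|\Phi_{T,t}(X)-Y\|_2^2\le4CT\mathcal E/\ell.$$
The function $g=g_*\circ\Phi_{T,t}$ proves (a).

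**Step 4: proof of (c).** We may take $p$ self-adjoint and $I(\lambda)<\infty$. Put $v=\tau p(X'+\sqrt TS')$ and fix $\eta>0$.

Let $x\in K^N$ have law close enough to $\lambda$, with $N$ large. By asymptotic freeness, with probability at least $1/2$ we have $x+\sqrt TG\in K^*$ and $|\operatorname{tr}p(x+\sqrt TG)-v|<\eta$. Thus
$$\lim N^{-2}\log\mu^{*N}(|\operatorname{tr}p-v|<\eta)\ge-I(\lambda).$$
On the other hand, uniform convexity bounds the probability that $\operatorname{tr}p$ deviates from its $\mu^{*N}$-mean by $u$ by $2e^{-cN^2u^2}$, where $c=c(p,n,R)$. That mean tends to $\tau p(Y)$ by Lemma 3. Therefore $|v-\tau p(Y)|\le\sqrt{I(\lambda)/c}$.

By Lemma 3, $I(\operatorname{law}X)=0$. Applying the same estimate to $X$ proves (c). ∎

## 5. Proof of Theorem A

### Gibbs laws

Let $\lambda$ be the law of $X$ and $a=\tau(X)$. Since $\chi(\lambda)>-\infty$, no $X_i$ is scalar. Hence $\max|a_i|<R$.

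For laws of mean $a$, the entropy can be computed from volumes in the slices $a+K^N$. Indeed, for small $\theta$ the maps
$$x\mapsto a+(1-\theta)(x-\operatorname{tr}x),\qquad(z,c)\mapsto a+(1-\theta)z+c\quad(z\in K^N,\ |c_i|\le\theta r)$$
carry sufficiently accurate microstates of either kind to microstates of the other kind. They change volumes by at most a factor $e^{(O(\theta)+o(1))N^2}$.

Choose $V_k\uparrow V$ such that each $V_k+\frac\kappa2\|\cdot\|_2^2$ is a continuous convex potential. The restrictions of $V_k(\cdot+a)$ to $K^N$ form a $\kappa$-model. Covering the compact space of laws by finitely many small neighbourhoods gives the Laplace principle
$$\mathcal P_k=\max_{\text{mean }a}(\chi-V_k),\qquad I_k(\operatorname{law}(X-a))=\mathcal P_k-\chi(\lambda)+V_k(\lambda).$$
The functions $\chi-V_k$ are upper semicontinuous and decrease on a compact space. So $\mathcal P_k\downarrow\chi(\lambda)-V(\lambda)$. It follows that $I_k(\operatorname{law}(X-a))\to0$ and $\sup_k\mathcal E_k<\infty$.

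Let $X^{(k)}=F^{(k)}(S)$ be given by Proposition 7. By Lemma 2 and (F1), these tuples form a relatively compact subset of $L^2$. Pass to a subsequence converging to some $\tilde X$. The pointwise weak limit of the $F^{(k)}$ along an ultrafilter is a Lipschitz function $F$, with $\operatorname{Lip}F\le600nR$ and $F(S)=\tilde X$.

By Proposition 7(c), $\tilde X+\sqrt TS'$ and $X-a+\sqrt TS'$ have the same law. Subtracting free cumulants shows that $\tilde X+a$ has law $\lambda$. The construction of $\tilde X$ used only $V$ and $a$, which proves uniqueness. We now identify $X$ with $\tilde X+a$.

Evaluate the functions from Proposition 7(a) at $\tilde X$. This gives
$$\operatorname{dist}_2\big(S,L^2(W^*(X))^n\big)\le C\sqrt{\mathcal E_k/\ell}+Ce^{\ell/2}\|X^{(k)}-\tilde X\|_2.$$
Let $k\to\infty$ and then $\ell\to\infty$. We get $W^*(X)=W^*(S)$, and Theorem B gives $C^*(X)\subset C^*(S)$. This proves part 1.

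For part 2, take $V_k=V$ and apply Proposition 7(b) and Theorem B.

### Solutions of (SD)

The final assertion of Theorem A follows from the next proposition.

**Proposition 8.** A smooth convex $V$ is a regular convex potential. If $X$ solves (SD) and $\|X\|<R$, then its law $\lambda$ maximizes $\chi-V$ on $\Sigma_R$.

*Proof.* The gradient $\mathcal DV(x)$ lies in $W^*(x)^n$, which gives (1). Its derivative is symmetric for the trace pairing and bounded for $\|\cdot\|$. By duality and interpolation it is bounded for $\|\cdot\|_2$. So $V$ is regular.

*Stationarity.* Consider the free chain
$$x_{j+1}=x_j-h\mathcal DV(x_j)+\sqrt{2h}\,S^{(j+1)},$$
started at a tuple $x$ close to $X$ in norm. There is $t_0>0$ such that it stays inside the ball for $jh\le t_0$. For a polynomial $p$, put $u_j(x)=\tau p(x_j)$. By the discrete Gronwall inequality, the first three Fréchet derivatives of $u_j$ are bounded uniformly for $jh\le t_0$.

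Let $X(s)=X+\sqrt2\,sS-s^2\mathcal DV(X)$, with $S$ free from $X$. For every polynomial $q$,
$$\tau q(X(s))=\tau q(X)+s^2\sum_i\big[(\tau\otimes\tau)(\partial_i\mathcal D_iq)-\tau(\mathcal D_iV\,\mathcal D_iq)\big](X)+O(s^3).$$
The bracket vanishes by (SD). If $V$ is replaced by a polynomial approximant in the chain, then $u_j$ becomes a polynomial in moments. So $s\mapsto u_j(X(s))$ has vanishing first and second derivatives at $0$, and this persists in the limit.

Since $u_{j+1}(X)=u_j(X(\sqrt h))$, we get $|u_j(X)-u_0(X)|\le Cjh^{3/2}$. Let $h\to0$. The solution of
$$dX_t=-\mathcal DV(X_t)\,dt+\sqrt2\,dS_t,\qquad X_0=X,$$
then has law $\lambda$ on $[0,t_0]$. By iteration it has law $\lambda$ for all $t$.

*Maximality.* Lemmas 3 and 4 hold with the same proofs without centering, with $K$ the whole ball of radius $R$. We use them in that form.

Replace the drift by $\nabla V_\varepsilon$. By (5) and monotonicity of $\nabla V_\varepsilon$, this changes $X_t$ by at most $C\varepsilon t$ in $\|\cdot\|_2$. Let $\pi$ be the projection onto $K$, and put
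$$f(x)=\sum_{w}|\tau w(\pi x)-\lambda(w)|,$$
summed over monomials of degree at most $d$. This function is Lipschitz.

Run the matrix Langevin diffusion for $V_{N,\varepsilon}$ from a lift $x_N\in K^N$ of $X$. Let $Q_t$ be its semigroup. Euler approximation and Lemma 3 give $Q_t1_\Gamma(x_N)\to1$ for $\Gamma=\{f\le C_d\varepsilon t\}$. Wang's Harnack inequality for convex potentials [BGL] states that
$$(Q_t1_\Gamma(x))^2\le Q_t1_\Gamma(y)\,e^{N^2\|x-y\|_2^2/2t}.$$
So $Q_t1_\Gamma\ge\frac14e^{-CN^2/t}$ on $K^N$. By invariance of $e^{-N^2V_{N,\varepsilon}}dx$,
$$\int_\Gamma e^{-N^2V_{N,\varepsilon}}\ge\tfrac14e^{-CN^2/t}\int_{K^N}e^{-N^2V}.$$
Apply Lemma 4(b) to $Lf$, and then the Laplace principle:
$$\max(\chi-V-Lf)\ge\max(\chi-V)-C/t-LC_d\varepsilon t-\eta(\varepsilon).$$
Let $\varepsilon\to0$, then $t\to\infty$, and finally $L,d\to\infty$. The left side decreases to $\chi(\lambda)-V(\lambda)$. ∎

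## 6. Strong convergence

The key step is a matrix analogue of Lemma 1.

**Proposition 9.** Let $h_N:\mathbb H_N\to M_N(\mathbb C)_{sa}$ be unitarily equivariant and $L$-Lipschitz for $\|\cdot\|_2$, with $\|h_N\|\le1$. If $\mathbb E\|h_N(G)\|_2^2\to0$, then $\mathbb E\|h_N(G)\|\to0$.

We use two known inequalities, in which $g,g'$ are independent standard Gaussian vectors.

- The Maurey–Pisier inequality [Pi]: a Lipschitz map $\phi$ into a finite-dimensional normed space satisfies
$$\mathbb E\|\phi(g)-\mathbb E\phi(g)\|\le\frac\pi2\,\mathbb E\Big\|\sum_\gamma g'_\gamma\partial_\gamma\phi(g)\Big\|.$$
- The Bandeira–Boedihardjo–van Handel inequality [BBvH]: matrices $A_\gamma$ with at most $d\ge2$ rows and columns satisfy
$$\mathbb E\Big\|\sum_\gamma g_\gamma A_\gamma\Big\|\le C(\sigma+v\log^{3/2}d).$$
Here $C$ is universal, $\sigma^2=\max(\|\sum A_\gamma A_\gamma^*\|,\|\sum A_\gamma^*A_\gamma\|)$ and $v=\sup_{|e|=1}\|\sum e_\gamma A_\gamma\|_{HS}$. The Hilbert–Schmidt norm is unnormalized.

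*Proof.* Identify $(\mathbb H_N,N\|\cdot\|_2)$ with $\mathbb R^D$. Let $W_s$ be a standard Brownian motion with $W_1=G$, and let $H_t$ be its semigroup. For $s<1$, consider the martingale
$$M^k_s=\nabla^kH_{1-s}h_N(W_s)\in M_N(\mathbb C)\otimes(\mathbb R^D)^{\otimes k}.$$
For $i+j=k$, let $\|M^k_s\|_{i,j}$ be its norm as an operator from $\mathbb C^N\otimes(\mathbb C^D)^{\otimes j}$ to $\mathbb C^N\otimes(\mathbb C^D)^{\otimes i}$. Put
$$a_k(s)=\max_{i+j=k}\lim_N\mathbb E\|M_s^k\|_{i,j}.$$

*Step 1: a growth bound.* For an index string $\alpha$, let $\mathrm{He}_\alpha(g)$ be the Wick product of the corresponding coordinates of $g$. For strings $\alpha,\beta$ of lengths $i,j$, integration by parts gives
$$\partial_\alpha\partial_\beta H_th_N(x)=(2/t)^{k/2}\,\mathbb E\big[h_N\big(x+\sqrt{t/2}\,(g+g')\big)\mathrm{He}_\alpha(g)\mathrm{He}_\beta(g')\big].$$
Also $\mathbb E|\sum_\alpha\mathrm{He}_\alpha(g)u_\alpha|^2\le i!\sum|u_\alpha|^2$ for vectors $u_\alpha$. By Cauchy–Schwarz,
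$$a_k(s)\le\sqrt{k!}\,\Big(\frac2{1-s}\Big)^{k/2}.\tag{9}$$

*Step 2: $a_k(0)=0$.* Bessel's inequality gives $\|M_0^k\|_{HS}^2\le Nk!\,\mathbb E\|h_N(G)\|_2^2$.

By equivariance, $M_0^k$ intertwines representations of $U(N)$ in which a scalar $z$ acts as multiplication by $z$. Every subrepresentation has dimension divisible by $N$, because its determinant is a power of $\det$. So every nonzero singular value has multiplicity at least $N$. Hence $\|M_0^k\|_{i,j}^2\le k!\,\mathbb E\|h_N(G)\|_2^2\to0$.

*Step 3: increments.* For $s'\le s<1$ we claim that
$$a_k(s)\le a_k(s')+C_0\sqrt{s-s'}\,a_{k+1}(s),\tag{10}$$
with $C_0$ universal.

Condition on $W_{s'}$ and apply the two inequalities above, with $A_\gamma=\partial_\gamma\nabla^kH_{1-s}h_N(W_s)$. The parameter $\sigma$ is the larger of $\|M^{k+1}_s\|_{i+1,j}$ and $\|M^{k+1}_s\|_{i,j+1}$. For a real unit vector $e$ we have $\|\partial_eh_N\|_{HS}\le L/\sqrt N$. Bessel's inequality then gives
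$$v\le2\sqrt{k!}\,(1-s)^{-k/2}L/\sqrt N.$$
The matrix dimensions are polynomial in $N$, so the term containing $v$ tends to $0$. This proves (10).

The same argument applies to $k=0$ and $s=1$, where $\sigma^2\le Nv^2\le4L^2$. It gives
$$\lim_N\mathbb E\|h_N(G)\|\le a_0(s')+CL\sqrt{1-s'}.\tag{11}$$

*Step 4: propagation.* Suppose $a_k(s_0)=0$ for all $k$. Let $m\ge1$, and suppose $a_{k+1}(s_0+u)\le Au^{(m-1)/2}$ for $0<u\le u_0<1-s_0$. Sum (10) along the points $s_0+uq^l$, $l\ge0$, where $q=m/(m+1)$. Since $q^m\le1/2$,
$$a_k(s_0+u)\le C_0Au^{m/2}\frac{\sqrt{1-q}}{1-q^{m/2}}\le\frac{4C_0A}{\sqrt m}\,u^{m/2}.$$
Starting from (9) for $a_{k+m}$ and iterating, we obtain
$$a_k(s)\le(4C_0)^m(s-s_0)^{m/2}\sqrt{\frac{(k+m)!}{m!}}\Big(\frac2{1-s}\Big)^{(k+m)/2}.$$
This tends to $0$ as $m\to\infty$ whenever $32C_0^2(s-s_0)<1-s$. Repeating the argument from $s_0=0$ shows that every $a_k$ vanishes on $[0,1)$. Now let $s'\to1$ in (11). ∎

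**Corollary 10.** For a $\kappa$-model and $x\sim\mu^N$, the traces and norms of polynomials in $x$ converge in probability along $\omega$ to those of $X=F(S)$.

*Proof.* We may replace $x$ by $F_N(G)$. Lemma 3 gives convergence of traces, and hence the lower bound on norms.

For the upper bound it suffices to treat self-adjoint $p$. Let $\phi:\mathbb R\to[0,1]$ be Lipschitz, zero on the spectrum of $p(X)$, and equal to $1$ outside its $\varepsilon$-neighbourhood. Lipschitz functional calculus is Lipschitz for $\|\cdot\|_2$, and $F_N$ is bounded in operator norm. So Proposition 9 applies to $h_N=\phi(p(F_N))$. With probability tending to $1$, no eigenvalue of $p(F_N(G))$ lies outside that neighbourhood. ∎

### Proof of Theorem C

Put $V=\tau(P)$. Convexity and integrability give $P(s)\ge c\sum|s_i|-C$ on $\mathbb R^n$, with $c>0$. Apply (1) to the diagonal in an eigenbasis of $x_i$. This gives
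$$V(x)\ge c\,\tau|x_i|-C\tag{12}$$
for matrices, and hence for all bounded embeddable tuples.

*Norm bound.* Condition $X^N$ on its lower right blocks of size $N-1$. The remaining coordinates $\zeta\in\mathbb R^{n(2N-1)}$ have density proportional to $e^{-\psi}$, with $\psi$ convex and $\psi(0)=0$. Let $s\in\mathbb R^n$ list the $(1,1)$ entries. Condition (1) for block diagonal matrices gives $\psi(\zeta)\ge N(P(s)-P(0))$.

Since $\psi(\zeta/2)\le\psi(\zeta)/2$, we have $\mathbb Ee^{\psi/2}\le2^{2nN}$. Markov's inequality, unitary invariance and a $1/4$-net of the unit sphere of $\mathbb C^N$ now give
$$\mathbb P(\|X^N\|>u)\le e^{-N(c'u-C')}\qquad(u>0).\tag{13}$$
Fix $R_0>C'/c'$, and let $R>2R_0$ be arbitrary.

*Uniqueness of the maximizer.* The function $V$ is strictly convex. Otherwise it would be affine on a segment, hence on a whole line because it is polynomial, contradicting (12).

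Suppose $\lambda\ne\lambda'$ both maximize $\chi-V$ on $\Sigma_R$. By compactness of the space of joint laws, there are $\eta>0$ and microstate neighbourhoods $\Gamma,\Gamma'$ of these laws such that
$$V\Big(\frac{x+x'}2\Big)\le\frac{V(x)+V(x')}2-\eta\qquad(x\in\Gamma,\ x'\in\Gamma').$$
The Prékopa–Leindler inequality gives $\mathbb P(\Gamma)\mathbb P(\Gamma')\le e^{-2\eta N^2}$. But maximality and (13) force both probabilities to be $e^{-o(N^2)}$ along $\omega$. So the maximizer $\lambda$ is unique.

*The limit law.* By the Laplace principle, the empirical law of $X^N$ converges to $\lambda$ in probability along $\omega$. By (13) and integration by parts, $\lambda$ belongs to $\Sigma_{R_0}$ and solves (SD).

Since $R$ can be arbitrarily large, Proposition 8 shows that $\lambda$ is the only bounded embeddable solution. In particular it does not depend on $\omega$, so the full sequence converges. Theorem A gives the C\*-isomorphism.

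*Norms.* Suppose norm convergence fails for some polynomial. Then it fails along some $\omega$. Condition on $\operatorname{tr}X^N=a_N$ and $\|X^N-a_N\|\le R$. By averaging, we can choose $a_N\to\tau(X)$ so that the conditioned matrices still converge in law to $X$ and norm convergence still fails. The conditioned tuples $X^N-a_N$ come from the convex model $V_N=V(\cdot+a_N)$ on the centered ball of radius $R$. This contradicts Corollary 10. ∎
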